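\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\newcommand{\ceil}[1]{\lceil #1 \rceil}
\newcommand{\deq}{\mathrel{\mathop:}=}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Snu}{S^{\nu}}
\newcommand{\alphamin}{\alpha_{\min}}

\newtheorem{theo}{Theorem}
\newtheorem{propo}{Proposition}[section]
\newtheorem{lemm}[propo]{Lemma}
\newtheorem{defi}{Definition}

\title{Multiscale sequence spaces and the converse \\ of the Dynin--Mityagin theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a Fréchet space with a basis is nuclear if and only if all its bases are unconditional, and that an arbitrary Fréchet space is nuclear if and only if all its basic sequences are unconditional. The first statement is reduced to the case of multiscale sequence spaces, of which Jaffard's spaces $\Snu$ are a model. The second rests on the fact that every non-nuclear Fréchet space has a non-nuclear closed subspace with a basis. Our method also gives a conditional basis in every quasi-Banach space with a basis and in every $\Snu$. Finally we show that the two diametral dimensions of a Fréchet--Schwartz space coincide.
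\end{abstract}

\section{Introduction}

A wavelet basis turns a function space into a sequence space. For Besov spaces, and for the spaces $\Snu$ of multifractal analysis, the resulting sequence space has two features: only the moduli of the coefficients matter, and the coefficients can be rearranged freely inside each scale. The first feature says that the basis is unconditional. Is this a merit of the particular basis, or can the topology of a space force it upon all of them?

The answer is classical at the two ends of the theory. Every basis of a nuclear Fréchet space is unconditional, whereas every Banach space with a basis has a conditional one. Between these ends lie the non-nuclear Schwartz and Montel spaces, and the spaces that are not locally convex. We shall see that, among Fréchet spaces, the dividing line is exactly nuclearity. The second feature is the key to the proof: a counterexample would have to contain a complemented space of multiscale type.

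\paragraph*{Notations.}
The scalar field $\K$ is $\R$ or $\C$. An \emph{F-space} is an infinite-dimensional complete metrizable topological vector space, and a \emph{Fréchet space} is a locally convex F-space. For $0<p\leq1$, a \emph{$p$-seminorm} is an absolutely homogeneous non-negative function whose $p$-th power is subadditive. A locally $p$-convex F-space always comes with an increasing sequence of $p$-seminorms $(\norm{\cdot}_k)_{k\geq1}$ defining its topology; for a Fréchet space we take $p=1$. We write $\abs{\cdot}_1$ and $\abs{\cdot}_2$ for the $\ell^1$ and $\ell^2$ norms, and $a\wedge b$ for the minimum of $a$ and $b$.

\subsection{$\Snu$ spaces}
\label{sec:Snu}

Let $\nu:\R\to\{-\infty\}\cup[0,1]$ be non-decreasing and right-continuous, with $\alphamin\deq\inf\{\alpha:\nu(\alpha)\geq0\}$ finite. The space $\Snu$ of Jaffard~\cite{Jaffard} consists of the sequences $(x_{j,k})_{j\geq0,\,0\leq k<2^j}$ such that, for all $\alpha\in\R$,
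\begin{equation}
\lim_{\eps\to0^+}\limsup_{j\to\infty}\frac1j\log_2\#\{k:\abs{x_{j,k}}\geq2^{-(\alpha+\eps)j}\}\leq\nu(\alpha).
\label{eq:Snu}
\end{equation}
It is an F-space for the topology given by the distances to the origin
\[
\inf\bigl\{C>0:\forall j,\ \#\{k:\abs{x_{j,k}}\geq C2^{-\alpha j}\}\leq C2^{(\nu(\alpha)+\eps)j}\bigr\},\qquad\alpha\in\R,\ \eps>0,
\]
and the unit vectors $e^{j,k}$ form an unconditional basis of it (see \cite{ABDJ,AB1}). Aubry and Bastin~\cite[\S~3.2]{AB1} proved that $\Snu$ is a Fréchet space exactly when
\begin{equation}
\liminf_{h\to0^+}\frac{\nu(\alpha+h)-\nu(\alpha)}{h}\geq1\quad\text{whenever }0\leq\nu(\alpha)<1.
\label{eq:AB}
\end{equation}
They also showed that $\Snu$ is never $p$-normable~\cite{AB1} and that, when locally $p$-convex, it is a Schwartz space which is not nuclear~\cite{AB2}. These spaces are thus typical of the intermediate range.

\subsection{Bases and nuclearity}

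Dynin and Mityagin~\cite{DM,Mityagin} proved in 1960 that every basis of a nuclear Fréchet space is absolute, hence unconditional. Pe{\l}czy\'nski and Singer~\cite{PS}, building on an example of Babenko~\cite{Babenko}, proved in 1964 that every Banach space with a basis has a conditional basis. These two theorems raise the question whether unconditionality of all bases characterizes nuclearity.

Wojty\'nski~\cite{Wojtynski} obtained a positive answer for countably Hilbert spaces. For general Fréchet spaces he obtained nuclearity under the stronger assumption that all bases are \emph{absolute} (see also \cite[21.10.6]{Jarchow}). When no basis is given, the corresponding question concerns basic sequences. Bellenot~\cite{Bellenot} showed that a non-Schwartz Fréchet space has a non-Schwartz subspace with a basis, and reduced the existence of conditional basic sequences in such spaces to questions on symmetric bases. To our knowledge both questions have remained open in general. Without local convexity, Albiac, Ansorena and Berasategui~\cite{AAB} recently pointed out that even the validity of the Pe{\l}czy\'nski--Singer theorem for quasi-Banach spaces is unclear.

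\subsection{Outline of the results}

We answer these three questions positively. After some preliminaries in \S~\ref{sec:prel}, we prove in \S~\ref{sec:bases} that \emph{every non-nuclear Fréchet space with a basis has a conditional basis} (Theorem~\ref{theo:bases}). In \S~\ref{sec:sequences} we find a non-nuclear subspace with a basis in any non-nuclear Fréchet space. It follows that \emph{a Fréchet space is nuclear if and only if all its basic sequences are unconditional} (Theorem~\ref{theo:sequences}). Local convexity is dropped in \S~\ref{sec:nonconvex}, which treats quasi-Banach spaces (Theorem~\ref{theo:quasi}) and all the spaces $\Snu$ (Theorem~\ref{theo:Snu}). The short \S~\ref{sec:diam}, independent of the others, settles the conjecture of Bessaga, Mityagin, Pe{\l}czy\'nski and Rolewicz on the diametral dimension (Theorem~\ref{theo:diam}).

Three ideas in \S~\ref{sec:bases} come from~\cite{PS}: perturbing a basis to obtain symmetry, using the Haar system, and concluding with Babenko's example. The use of that example on large blocks of a non-nuclear space follows~\cite{Wojtynski}. In a Banach space it is enough to find Euclidean subspaces of dimension $\log N$ in blocks of dimension $N$. This is too little for us, because such subspaces may span a nuclear space. The additional step is to use the hypothesis once more, on the Walsh system, which makes the whole block Euclidean. The main tool of \S~\ref{sec:sequences} is a random selection lemma that handles many seminorms at once.

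\section{Preliminaries}
\label{sec:prel}

\subsection{Bases}

We recall some standard facts~\cite{Jarchow,Rolewicz}. A sequence $(e_n)$ is a \emph{basis} of an F-space $E$ if each $x\in E$ has a unique expansion $x=\sum x_ne_n$. The partial sum projections are then equicontinuous. A \emph{basic sequence} is a basis of its closed span. A linearly independent sequence is basic as soon as its partial sum projections are equicontinuous on its linear span.

A basis is \emph{unconditional} if all the expansions converge unconditionally, and \emph{conditional} otherwise. In the first case the coordinate projections $Q_Bx\deq\sum_{n\in B}x_ne_n$ and the sign changes $x\mapsto\sum\pm x_ne_n$ are equicontinuous. If moreover $E$ is locally $p$-convex, so are the multiplications by scalar sequences bounded by $1$. We may then assume that the $p$-seminorms are \emph{solid}, that is, non-decreasing functions of the moduli $\abs{x_n}$.

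\begin{lemm}
\label{lemm:GP}
Let $E$ be a Fréchet space with a basis $(e_n)$ and let $q\geq1$ be an integer. Then $E$ is nuclear if and only if, with the convention $0/0=0$,
\begin{equation}
\forall k\ \exists l\geq k,\qquad\sum_n\bigl(\norm{e_n}_k/\norm{e_n}_l\bigr)^q<\infty.
\label{eq:GP}
\end{equation}
\end{lemm}

\begin{proof}
The ratios are at most $1$, and Hölder's inequality applied to a product of $q$ successive ratios shows that \eqref{eq:GP} does not depend on $q$. Take $q=1$. If $E$ is nuclear, the Dynin--Mityagin theorem identifies it with the Köthe space of matrix $(\norm{e_n}_k)$. The same identification follows from~\eqref{eq:GP}, since $\sup_n\abs{x_n}\norm{e_n}_l$ is a continuous seminorm. For a Köthe space, \eqref{eq:GP} is the Grothendieck--Pietsch criterion \cite[Chapter~28]{MV}.
\end{proof}

\subsection{Changing a basis block by block}

\begin{defi}
An F-space has \emph{property $(U)$} if it has a basis and all its bases are unconditional.
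\end{defi}

Let $E$ have $(U)$, let $(e_n)$ be a basis of $E$, and let $(A_j)_{j\geq1}$ be disjoint non-empty finite sets of indices. We write $X_j$ for the span of $\{e_n:n\in A_j\}$, $X$ for the closed span of all the $X_j$, and $x^j\deq Q_{A_j}x$. Any basis of $X$, interlaced with the remaining $e_n$, is a basis of $E$. Hence $X$ has $(U)$ too.

\begin{lemm}
\label{lemm:block}
Choose a basis in each $X_j$, with partial sum projections $P_{j,r}$. Suppose that $P_{j,r_j}x^j\to0$ for every $x\in X$ and every choice of $(r_j)$. Then these bases, listed one after the other, form an unconditional basis of $X$.
\end{lemm}

\begin{proof}
The partial sums $\sum_{i<j}x^i+P_{j,r}x^j$ tend to $x$. The expansion is unique because the $Q_{A_j}$ are continuous, and it is unconditional by $(U)$.
\end{proof}

In the locally $p$-convex case, we call a family of operators, each acting on one of the $X_j$, \emph{equicontinuous} if for every $k$ there are $l$ and $C$ such that $\norm{Ty}_k\leq C\norm{y}_l$ for all $T$ in the family and all $y$ in the domain of $T$. Since $x^j\to0$, the lemma gives the following principle.
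\begin{equation}
\parbox{0.8\textwidth}{\emph{If bases of the spaces $X_j$ have equicontinuous partial sum projections, then their coordinate projections and their sign changes are equicontinuous.}}
\label{eq:principle}
\end{equation}

\begin{lemm}
\label{lemm:shear}
Let $n_j\in A_j$ and let $u_j\in X_j$ have a zero coordinate at $n_j$. If $x_{n_j}u_j\to0$ for every $x\in E$, then $\sum_jx_{n_j}u_j$ converges for every $x\in E$ and defines a continuous operator.
\end{lemm}

\begin{proof}
Take as a basis of $X_j$ the vector $e_{n_j}+u_j$ followed by the other $e_n$, $n\in A_j$. The partial sums of $x^j$ in this basis have the form
\[
Q_Bx^j+Q_{A_j\setminus B}(x_{n_j}u_j),\qquad n_j\in B\subset A_j,
\]
so they tend to $0$. By Lemma~\ref{lemm:block} the subseries $\sum_jx_{n_j}(e_{n_j}+u_j)$ converges, and therefore so does $\sum_jx_{n_j}u_j$. Continuity follows from the Banach--Steinhaus theorem.
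\end{proof}

\subsection{Two finite-dimensional bases}
\label{sec:two}

The first one is a quantitative form of Babenko's example.

\begin{lemm}
\label{lemm:Babenko}
There are $K,c>0$ such that every Euclidean space of dimension $N$ has a basis whose partial sum projections have norm at most $K$, and for which some sign change has norm at least $cN^{1/4}$.
\end{lemm}

\begin{proof}
The partial sums of Fourier series are uniformly bounded operators on the Hilbert space $L^2([-\pi,\pi],\abs{t}^{-1/2}dt)$, see~\cite{Babenko}. Consider the functions $\cos nt$, $0\leq n<N$, in this space. Their sum is at least $N/2$ for $\abs{t}\leq1/N$, so its squared norm is at least $N^{3/2}$. The mean over all signs of $\norm{\sum_n\pm\cos nt}^2$ is $\sum_n\norm{\cos nt}^2\leq4\sqrt{\pi}N$. Some choice of signs does not exceed this mean, and the corresponding sign change maps the signed sum to the plain one.
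\end{proof}

The second one, needed only in \S~\ref{sec:nonconvex}, is the \emph{difference basis} of $\K^N$, namely $f_1\deq e_1$ and $f_r\deq e_r-e_{r-1}$ for $r\geq2$. Its partial sum projections are
\begin{equation}
P_ry=\sum_{i<r}y_ie_i+\Bigl(\sum_{i\geq r}y_i\Bigr)e_r.
\label{eq:diff}
\end{equation}
Alternating signs map $e_N=\sum_rf_r$ to a vector whose $N$ coordinates all have modulus at least $1$.

\section{Bases of non-nuclear spaces}
\label{sec:bases}

\subsection{Reduction to multiscale spaces}

\begin{defi}
A \emph{multiscale space} is a locally $p$-convex F-space $X$ with an unconditional basis whose index set is partitioned into \emph{scales} $A_j$ of cardinal $N_j=2^{d_j}$, and whose $p$-seminorms are solid and invariant under the permutations that preserve every scale. Its \emph{weights} are $\omega_k(j)\deq\norm{e_n}_k$, $n\in A_j$.
\end{defi}

\begin{propo}
\label{propo:reduction}
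A non-nuclear Fréchet space with $(U)$ has a complemented subspace which is a multiscale space (with $p=1$), has $(U)$, and satisfies
\begin{equation}
N_j\to\infty,\qquad\omega_1(j)=1,\qquad\omega_j(j)\leq2N_j^{1/10}.
\label{eq:weights}
\end{equation}
\end{propo}

\begin{proof}
Fix a basis $(e_n)$ and solid seminorms. By Lemma~\ref{lemm:GP} with $q=11$, after discarding finitely many seminorms we have $\sum_n(\norm{e_n}_1/\norm{e_n}_j)^{11}=\infty$ for all $j$. We keep only the indices with $\norm{e_n}_1\neq0$, and normalize so that $\norm{e_n}_1=1$.

Suppose that $A_1,\dots,A_{j-1}$ have been chosen. Sort the remaining indices into classes according to the value of $(\floor{\log_2\norm{e_n}_k})_{k\leq j}$. At most $(t+1)^j$ classes have last entry $t$. If for every $t$ each of them had fewer than $2^{10t+j}$ elements, the sum of $\norm{e_n}_j^{-11}$ over the remaining indices would be at most $\sum_t(t+1)^j2^{j-t}<\infty$. So for some $t$ we can choose, inside one such class, a set $A_j$ of cardinal $N_j\deq2^{10t+j}$. For $n,n'\in A_j$ we then have
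\begin{equation}
\norm{e_n}_j\leq2N_j^{1/10}\qquad\text{and}\qquad\norm{e_{n'}}_k\leq2\norm{e_n}_k\quad(k\leq j).
\label{eq:class}
\end{equation}

Let $X$ be the closed span of these blocks and $\Pi$ the group of permutations of $\bigcup_jA_j$ that preserve each $A_j$. Consider an involution in $\Pi$, with transpositions $\{n_i,n_i'\}$; we may assume that there are infinitely many of them. By~\eqref{eq:class}, $x_{n_i}e_{n_i'}\to0$ and $x_{n_i'}e_{n_i}\to0$ for every $x$. Two applications of Lemma~\ref{lemm:shear}, with the pairs as blocks, show that the involution acts continuously on $X$. Every permutation of a finite set is a product of two involutions, so every $\pi\in\Pi$ acts continuously on $X$.

For a fixed $x\in X$, the series $\sum_j\pi x^j$ thus converges for every $\pi\in\Pi$. It converges uniformly in $\pi$. Otherwise there would be $k$, $\eps>0$, disjoint finite intervals $I_i$ and $\pi_i\in\Pi$ with $\norm{\sum_{j\in I_i}\pi_ix^j}_k\geq\eps$, and a permutation agreeing for each $i$ with $\pi_i$ on the scales in $I_i$ would give a divergent series. The orbit of $x$ is therefore bounded, and $\Pi$ is equicontinuous by the Banach--Steinhaus theorem. The seminorms $\sup_{\pi\in\Pi}\norm{\pi x}_k$ have all the required properties.
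\end{proof}

\subsection{From Haar to Walsh}

We regard $X_j$ as the space of functions on $A_j$, equipped with the uniform probability. A multiscale space has the \emph{averaging property} if the conditional expectations with respect to all partitions of all the $A_j$ form an equicontinuous family. This is automatic when $p=1$, because a conditional expectation is a mean of permutations.

\begin{propo}
\label{propo:Hilbert}
Let $X$ be a multiscale space with $(U)$ and the averaging property. For every $k$ there are $l$ and $C$ such that, for all $j$ and $y\in X_j$,
\begin{equation}
\omega_k(j)\abs{y}_2\leq C\norm{y}_l\qquad\text{and}\qquad\norm{y}_k\leq C\omega_l(j)\abs{y}_2.
\label{eq:Hilbert}
\end{equation}
\end{propo}

\begin{proof}
Identify $A_j$ with $\{-1,1\}^{d_j}$, with coordinates $t_1,\dots,t_{d_j}$. Let $\mathcal{E}_i$ be the conditional expectation given $t_1,\dots,t_i$, and $D_i\deq\mathcal{E}_i-\mathcal{E}_{i-1}$. The Haar basis of $X_j$ consists of the constant $\one$ followed, for $i=1,\dots,d_j$, by the functions $t_i\one_B$, where $B$ runs through the atoms determined by $t_1,\dots,t_{i-1}$. Its partial sum projections are conditional expectations. By~\eqref{eq:principle}, the operators $\sum_{i\in S}D_i$, for $S\subset\{1,\dots,d_j\}$ and $j\geq1$, are equicontinuous.

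Now order the Walsh functions $w_S\deq\prod_{i\in S}t_i$ by increasing values of $\sum_{i\in S}2^i$. For $R\neq S$, the function $w_R$ precedes $w_S$ exactly when $\max(R\triangle S)\in S$. Moreover $w_Rw_S=w_{R\triangle S}$, and $D_i$ is the projection onto the $w_R$ with $\max R=i$. Hence, as observed by Paley~\cite{Paley}, the projection onto the Walsh functions that precede $w_S$ is
\[
y\mapsto w_S\sum_{i\in S}D_i(w_Sy).
\]
Multiplication by $w_S$ preserves the $p$-seminorms, so these projections are equicontinuous and \eqref{eq:principle} applies again. Let $\mathcal{M}_j$ be the group of sign changes of the Walsh basis of $X_j$. Given $k$, we obtain $l$ and $C$, independent of $j$, such that
\begin{equation}
\norm{y}_k\leq\norm{y}_k'\deq\max_{M\in\mathcal{M}_j}\norm{My}_k\leq C\norm{y}_l\qquad(y\in X_j).
\label{eq:Walsh}
\end{equation}

Let $y\in X_j$ with $\abs{y}_2=N_j^{1/2}$, so that $\abs{y}^2$ has mean $1$. If $M$ is uniformly distributed in $\mathcal{M}_j$, then for each $t\in A_j$ the value $My(t)$ is a Rademacher sum of variance $1$, whose fourth absolute moment is at most $3$. We can thus fix $M$ so that, for $z\deq My$, the mean of $\abs{z}^4$ is at most $3$. The mean of $\abs{z}^2$ is still $1$.

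By the Paley--Zygmund inequality, $\abs{z}\geq1/2$ on a set $B$ of probability at least $3/16$. Since $A_j$ is covered by six sets having the cardinal of $B$, solidity and symmetry give
\begin{equation}
\norm{\one_{A_j}}_k\leq6^{1/p}\norm{\one_B}_k\leq2\cdot6^{1/p}\norm{z}_k\leq2\cdot6^{1/p}C\norm{y}_l.
\label{eq:lower}
\end{equation}

For the opposite estimate we truncate, in the manner of~\cite{dLKK}. Write $z=z'+z''$, where $z'$ retains the values of modulus at most $4$. The mean of $\abs{z''}^2$ is at most $3/16<1/4$. Let $K_j<\infty$ be the supremum of $\norm{\cdot}_k'$ on the Euclidean sphere of radius $N_j^{1/2}$ in $X_j$. The $p$-seminorm $\norm{\cdot}_k'$ is invariant under $\mathcal{M}_j$, so by~\eqref{eq:Walsh}
\[
(\norm{y}_k')^p=(\norm{z}_k')^p\leq\bigl(4C\norm{\one_{A_j}}_l\bigr)^p+(K_j/2)^p.
\]
Taking the supremum over $y$ we get
\begin{equation}
\norm{y}_k\leq K_j\leq4C(1-2^{-p})^{-1/p}\norm{\one_{A_j}}_l.
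\label{eq:upper}
\end{equation}

By homogeneity, \eqref{eq:lower} and \eqref{eq:upper} give \eqref{eq:Hilbert} with $\psi_k(j)\deq N_j^{-1/2}\norm{\one_{A_j}}_k$ in place of $\omega_k(j)$. Applied to a basis vector $e_n$, these inequalities read $\psi_k(j)\leq C\omega_l(j)$ and $\omega_k(j)\leq C\psi_l(j)$. So we may replace $\psi$ by $\omega$, at the cost of increasing $l$ and $C$.
\end{proof}

\begin{propo}
\label{propo:growth}
Under the same assumptions, there are $m$ and $C$ such that $N_j^{1/4}\omega_1(j)\leq C\omega_m(j)$ for all $j$.
\end{propo}

\begin{proof}
Take in each $(X_j,\abs{\cdot}_2)$ the basis of Lemma~\ref{lemm:Babenko}, and a sign change $M_j$ of Euclidean norm at least $cN_j^{1/4}$. By~\eqref{eq:Hilbert} the partial sum projections are equicontinuous, hence by~\eqref{eq:principle} so are the $M_j$. Using \eqref{eq:Hilbert} again, we find indices and constants independent of $j$ such that, for $y\in X_j$,
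\[
\omega_1(j)\abs{M_jy}_2\leq C_1\norm{M_jy}_l\leq C_2\norm{y}_{l'}\leq C_3\,\omega_m(j)\abs{y}_2.\qedhere
\]
\end{proof}

\subsection{The converse of the Dynin--Mityagin theorem}

\begin{theo}
\label{theo:bases}
A Fréchet space with a basis is nuclear if and only if all its bases are unconditional.
\end{theo}

\begin{proof}
The necessity is the Dynin--Mityagin theorem. If a non-nuclear Fréchet space had $(U)$, Proposition~\ref{propo:growth} would apply to the multiscale space given by Proposition~\ref{propo:reduction}. By~\eqref{eq:weights} we would have $N_j^{1/4}\leq2CN_j^{1/10}$ for all $j\geq m$, which is impossible since $N_j\to\infty$.
\end{proof}

\section{Basic sequences}
\label{sec:sequences}

In this section $E$ is an arbitrary Fréchet space, and we look for a basic sequence that inherits its non-nuclearity. Mazur's classical construction extracts about $\log N$ vectors from $N$ dimensions. This suffices only when $E$ is very far from nuclear. In the other case we shall extract a power of $N$ vectors with a logarithmic basis constant, and the logarithm will be absorbed by passing to the next seminorm.

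\subsection{Two selection lemmas}

We begin with Mazur's lemma, keeping track of the codimension.

\begin{lemm}
\label{lemm:Mazur}
Let $F\subset E$ be a subspace of finite dimension $d$, and let $m\geq1$. There is a subspace $Y(F,m)$ of codimension at most $m25^d$ such that
\[
\norm{x}_k\leq2\norm{x+y}_k\qquad(x\in F,\ y\in Y(F,m),\ k\leq m).
\]
\end{lemm}

\begin{proof}
For each $k\leq m$, the set $\{x\in F:\norm{x}_k=1\}$ contains a $1/2$-net for $\norm{\cdot}_k$ with at most $5^{2d}$ points. For each of these points take a linear form $f$ equal to $1$ there, with $\abs{f}\leq\norm{\cdot}_k$. The intersection of all the kernels has the required property.
\end{proof}

Passing to a subset in order to make norming functionals small on the other vectors is a familiar device, used for instance by Alon and Milman~\cite{AM}. In the next lemma we apply it to the norming functionals of all linear combinations, and we allow exceptional vectors, which are then removed by iteration.

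\begin{lemm}
\label{lemm:random}
Let $d\geq\max(9,m)$ be an integer and $N\deq d^{27}$. Suppose that $z_1,\dots,z_N\in E$ satisfy
\[
\norm{z_n}_1\geq1\quad(n\leq N),\qquad\Bigl\lVert\sum_na_nz_n\Bigr\rVert_m\leq d\abs{a}_2\quad(a\in\K^N).
\]
Then one can choose $y_1,\dots,y_d$ among the $z_n$ so that, for all $x=\sum_ia_iy_i$, all $I\subset\{1,\dots,d\}$ and all $k\leq m$,
\[
\max_i\abs{a_i}\leq2\norm{x}_1\qquad\text{and}\qquad\Bigl\lVert\sum_{i\in I}a_iy_i\Bigr\rVert_k\leq2(1+\log_2d)\norm{x}_k.
\]
\end{lemm}

\begin{proof}
For each $k\leq m$ and $u\in E$, fix a linear form $f_{k,u}$ with $\abs{f_{k,u}}\leq\norm{\cdot}_k$ and $f_{k,u}(u)=\norm{u}_k$. The hypothesis gives $\sum_n\abs{f_{k,u}(z_n)}^2\leq d^2$. So $\abs{f_{k,u}(z_n)}>d^{-2}$ for at most $d^6$ values of $n$, that is, for a proportion at most $d^{-21}$. Fix also a $d^{-3}$-net $\mathcal{D}$ of the unit ball of $\K$, with at most $9d^6\leq d^7$ points.

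Draw $y_1,\dots,y_d$ independently and uniformly from the list $z_1,\dots,z_N$. For $k\leq m$, a set $I$ of cardinal $r\geq1$ and $b\in\mathcal{D}^I$, put
\[
u\deq\sum_{i\in I}b_iy_i,\qquad J(k,I,b)\deq\{i\notin I:\abs{f_{k,u}(y_i)}>d^{-2}\}.
\]
The form $f_{k,u}$ depends only on the $y_i$ with $i\in I$. Conditioning on these, and writing $q\deq\floor{r/2}+1$, we obtain
\[
\mathbb{P}\bigl(\#J(k,I,b)>r/2\bigr)\leq d^qd^{-21q}\leq d^{-10r}.
\]
There are at most $md^rd^{7r}\leq d^{9r}$ triples $(k,I,b)$ with $\#I=r$, and $\sum_{r\geq1}d^{-r}<1$. We can therefore fix $y_1,\dots,y_d$ such that $\#J(k,I,b)\leq\#I/2$ for every triple.

Let $x=\sum_ia_iy_i$ with $\max_i\abs{a_i}=1$, and write $x_I\deq\sum_{i\in I}a_iy_i$. Given $k$ and $I\neq\emptyset$, choose $b\in\mathcal{D}^I$ with $\abs{a_i-b_i}\leq d^{-3}$ on $I$. Let $u$, $f\deq f_{k,u}$ and $J\deq J(k,I,b)$ be as above. Since $\norm{y_i}_k\leq d$ we have $\norm{x_I-u}_k\leq1/d$, and so $\norm{x_I}_k\leq\abs{f(x_I)}+2/d$. In the identity
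\[
f(x_I)=f(x)-f(x_J)-\sum_{i\notin I\cup J}a_if(y_i)
\]
the last sum has modulus at most $1/d$. We have thus associated with $I$ a set $J$ such that
\begin{equation}
\norm{x_I}_k\leq\norm{x}_k+\norm{x_J}_k+3/d,\qquad\#J\leq\#I/2.
\label{eq:halving}
\end{equation}

Take first $k=1$ and $I=\{i\}$ with $\abs{a_i}=1$. Then $J$ is empty, so $\norm{x}_1\geq1-3/d\geq1/2$. This is the first assertion, and it also shows that $3/d\leq\norm{x}_k$ for every $k$. For general $k$ and $I$ we iterate~\eqref{eq:halving}. Each step costs at most $2\norm{x}_k$, and the empty set is reached after at most $1+\log_2d$ steps.
\end{proof}

\subsection{Gelfand and Weyl numbers}

Let $k\leq l$ and $n\geq0$. The \emph{Gelfand number} $\gamma_n(l,k)$ is the infimum of the $c>0$ such that $\norm{x}_k\leq c\norm{x}_l$ on some subspace of $E$ of codimension at most $n$.

The \emph{Weyl number} $\chi_n(l,k)$, introduced by Pietsch~\cite{Pietsch}, is the infimum of the $c>0$ with the following property. For every finite-dimensional Euclidean space $H$ and every linear map $T:H\to E$ with $\norm{Th}_l\leq\abs{h}_2$, one has $\norm{Th}_k\leq c\abs{h}_2$ on some subspace of $H$ of codimension at most $n$.

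Both numbers are at most $1$ and are non-increasing in $n$ and in $l$. By restricting twice to a subspace we see that, for $k\leq l\leq m$,
\begin{equation}
\gamma_{n+n'}(m,k)\leq\gamma_n(m,l)\gamma_{n'}(l,k),\qquad\chi_{n+n'}(m,k)\leq\chi_n(m,l)\chi_{n'}(l,k).
\label{eq:mult}
\end{equation}
The next lemma is a consequence of known properties of Weyl numbers; we include the argument.

\begin{lemm}
\label{lemm:Weyl}
If $E$ is not nuclear, there is $k$ such that the sequence $(n^{1/27}\chi_n(l,k))_n$ is unbounded for every $l\geq k$.
\end{lemm}

\begin{proof}
Suppose the contrary. Repeated use of~\eqref{eq:mult} gives, for every $k$, an $l$ with $\chi_n(l,k)=O(n^{-2})$. Let $T:\K^D\to E$ satisfy $\norm{Th}_l\leq\abs{h}_2$, and let $\eps>0$. For $0\leq n<D$ there is a subspace $H_n$ of dimension at least $D-n$ on which $\norm{Th}_k\leq(\chi_n(l,k)+\eps)\abs{h}_2$. Choosing successively $h_{D-1},\dots,h_0$, we obtain an orthonormal basis with $h_n\in H_n$. If $(g_i)$ is the canonical basis of $\K^D$, Minkowski's inequality gives
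\[
\Bigl(\sum_i\norm{Tg_i}_k^2\Bigr)^{1/2}\leq\sum_{n<D}\norm{Th_n}_k\Bigl(\sum_i\abs{\langle g_i,h_n\rangle}^2\Bigr)^{1/2}\leq\sum_{n\geq0}\chi_n(l,k)+D\eps.
\]
Letting $\eps\to0$, we see that the canonical map between the Banach spaces associated with $\norm{\cdot}_l$ and $\norm{\cdot}_k$ is $2$-summing. A product of two $2$-summing operators is nuclear \cite[Chapter~5]{DJT}, so $E$ is nuclear.
\end{proof}

\subsection{A non-nuclear subspace with a basis}

\begin{propo}
\label{propo:local}
If $E$ is not nuclear, its seminorms can be chosen so that the following holds. For every $m$ and every subspace $Y$ of finite codimension, there are linearly independent vectors $y_1,\dots,y_d\in Y$ such that
\begin{enumerate}
\item[(i)] $\norm{\cdot}_1$ is a norm on their span;
\item[(ii)] $\norm{\sum_{i\leq r}a_iy_i}_k\leq2\norm{\sum_{i\leq d}a_iy_i}_{k+1}$ for all $a\in\K^d$, $r\leq d$ and $k<m$;
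\item[(iii)] $\sum_{i\leq d}\norm{y_i}_1/\norm{y_i}_m\geq1$.
\end{enumerate}
\end{propo}

\begin{proof}
\underline{First case:} There is $k$ such that $(\sqrt{\log n}\,\gamma_n(l,k))_n$ is unbounded for every $l\geq k$. Discarding the first seminorms, we assume that $k=1$.

Let $m$ and $Y$ be given. With $d\deq\ceil{\sqrt{\log n}}$, we can choose $n$ so large that
\[
\gamma_n(m,1)>1/d\qquad\text{and}\qquad\operatorname{codim}Y+dm25^d\leq n.
\]
Every subspace of codimension at most $n$ then contains a vector $y$ with $\norm{y}_1>\norm{y}_m/d$. We choose $d$ such vectors successively, taking $y_{r+1}$ in $Y$ and in all the spaces $Y(\operatorname{span}(y_1,\dots,y_s),m)$, $s\leq r$, of Lemma~\ref{lemm:Mazur}. Property (iii) is clear. For each $k\leq m$ the partial sum projections have norm at most $2$ with respect to $\norm{\cdot}_k$, which gives (ii). With $k=1$ it also gives $\abs{a_r}\norm{y_r}_1\leq4\norm{\sum_ia_iy_i}_1$, whence independence and (i).

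\underline{Second case:} For every $k$ there is $l$ with $\gamma_n(l,k)=O((\log n)^{-1/2})$. We pass to a subsequence of the seminorms, starting with the one given by Lemma~\ref{lemm:Weyl}. By~\eqref{eq:mult} this can be done so that
\[
\gamma_n(k+1,k)=O\bigl((\log n)^{-2}\bigr)\ \text{ for every }k,\qquad\sup_nn^{1/27}\chi_n(m,1)=\infty\ \text{ for every }m.
\]
Let $m$ and $Y$ be given, and put $d\deq\floor{(n/2)^{1/27}}$. If $n$ is large, then $d\geq\max(9,m)$, $\operatorname{codim}Y\leq n/4$, and for each $k<m$ the inequality
\begin{equation}
(1+\log_2d)\norm{x}_k\leq\norm{x}_{k+1}
\label{eq:slack}
\end{equation}
holds on a subspace of codimension at most $n/(4m)$. The intersection $Z$ of $Y$ with these subspaces has codimension at most $n/2$.

We fix such an $n$ for which in addition $\chi_n(m,1)>1/d$. After rescaling, this yields a map $T:H\to E$ with $\norm{Th}_m\leq d\abs{h}_2$, such that every subspace of $H$ of codimension at most $n$ contains a unit vector $h$ with $\norm{Th}_1>1$. Since $N\deq d^{27}\leq n/2$, we can choose successively $N$ orthonormal vectors of this kind in $T^{-1}(Z)$. Their images under $T$ satisfy the hypotheses of Lemma~\ref{lemm:random}, which provides $y_1,\dots,y_d\in Z$. The first conclusion of that lemma gives independence and (i). The second one, together with~\eqref{eq:slack}, gives (ii). Finally (iii) holds because $\norm{y_i}_1\geq1$ and $\norm{y_i}_m\leq d$.
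\end{proof}

\begin{theo}
\label{theo:sequences}
For a Fréchet space $E$ the following assertions are equivalent.
\begin{enumerate}
\item $E$ is nuclear;
\item every basic sequence in $E$ is unconditional;
\item every closed subspace of $E$ that has a basis is nuclear.
\end{enumerate}
\end{theo}

\begin{proof}
Subspaces of nuclear spaces are nuclear, so $1\Rightarrow2$ is the Dynin--Mityagin theorem. The implication $2\Rightarrow3$ follows from Theorem~\ref{theo:bases}.

To prove $3\Rightarrow1$, suppose that $E$ is not nuclear. For $m=1,2,\dots$ we apply Proposition~\ref{propo:local} with
\[
Y\deq\bigcap_{s<m}Y(F_1+\dots+F_s,s)
\]
(so $Y=E$ if $m=1$), and call $F_m$ the span of the vectors obtained. For a finite sum $x=\sum_mx^m$ with $x^m\in F_m$, Lemma~\ref{lemm:Mazur} gives
\begin{equation}
\Bigl\lVert\sum_{m\leq s}x^m\Bigr\rVert_k\leq2\norm{x}_k\qquad(s\geq k).
\label{eq:FDD}
\end{equation}
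In particular $\norm{x^m}_1\leq4\norm{x}_1$ for all $m$. By (i), the sequence $(y_n)$ obtained by listing all the chosen vectors in order is linearly independent.

Fix $k$ and consider a partial sum of $x$ along $(y_n)$ that stops inside $F_m$. If $m\geq k+2$, then \eqref{eq:FDD} and (ii) bound its $k$-th seminorm by
\[
2\norm{x}_k+2\norm{x^m}_{k+1}\leq10\norm{x}_{k+1}.
\]
If $m\leq k+1$, this seminorm is at most $C_k\sum_{s\leq k+1}\norm{x^s}_1\leq4(k+1)C_k\norm{x}_1$, because $\norm{\cdot}_1$ is a norm on each of the finite-dimensional spaces $F_s$. So the partial sum projections are equicontinuous and $(y_n)$ is basic. By (iii), each block $F_m$ with $m\geq l$ contributes at least $1$ to $\sum_n\norm{y_n}_1/\norm{y_n}_l$. This series therefore diverges for every $l$, and by Lemma~\ref{lemm:GP} the closed span of $(y_n)$ is not nuclear.
\end{proof}

\section{Beyond local convexity}
\label{sec:nonconvex}

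Theorem~\ref{theo:sequences} does not extend to all F-spaces, since Kalton~\cite{Kalton} constructed a quasi-Banach space without any basic sequence. For Theorem~\ref{theo:bases} the difficulty is that the averaging property may fail. In the two situations below, Lemma~\ref{lemm:shear} leaves only two possibilities: either averaging is continuous after all, or summation is, and then the difference basis can be used.

\subsection{Quasi-Banach spaces}

\begin{theo}
\label{theo:quasi}
Every infinite-dimensional quasi-Banach space with a basis has a conditional basis.
\end{theo}

\begin{proof}
Suppose that the space has $(U)$. By the Aoki--Rolewicz theorem~\cite{Rolewicz} its topology is given by a $p$-norm. We take it solid with respect to a basis $(e_n)$, with $\norm{e_n}=1$.

We claim that there are $n_0$ and $C$ such that
\begin{equation}
\Bigl\lVert\sum_{n\in F}x_nu_n\Bigr\rVert\leq C\Bigl\lVert\sum_{n\in F}x_ne_n\Bigr\rVert
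\label{eq:dom}
\end{equation}
whenever $\norm{u_n}\leq1$ and the set $F$ and the supports of the $u_n$ are pairwise disjoint finite subsets of $[n_0,\infty)$. Otherwise we could find such systems on successive intervals of integers, with best constants tending to infinity. Taken together they would satisfy the hypothesis of Lemma~\ref{lemm:shear}, because $x_n\to0$ for every $x$, and the resulting operator would be unbounded.

We now work in the closed span $X$ of $(e_n)_{n\geq n_0}$, which has $(U)$, and renumber its basis from $1$. Applying \eqref{eq:dom} twice, through a distant set of basis vectors, we remove the condition that $F$ be disjoint from the supports of the $u_n$. In particular all permutations are uniformly bounded, and we may assume that the $p$-norm is invariant under them. For finitely supported $x$ and $y$, let $x\otimes y$ be any arrangement of the products $x_ny_{n'}$. Then \eqref{eq:dom} gives, with a new constant $C\geq1$,
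\begin{equation}
\norm{x\otimes y}\leq C\norm{x}\norm{y}.
\label{eq:tensor}
\end{equation}
Let $\varphi(s)\deq\norm{e_1+\dots+e_s}$, and let $x^*$ be the non-increasing rearrangement of $(\abs{x_n})$.

\underline{First case:} $C\varphi(s)\geq s$ for all $s$. Then $x_s^*\leq C\norm{x}/s$, so that $\abs{x}_1\leq C(1+\log N)\norm{x}$ if $x$ has $N$ non-zero coordinates. We apply this to the $r$-th tensor power of $x$ and use~\eqref{eq:tensor}:
\[
\abs{x}_1^r\leq C^r(1+r\log N)\norm{x}^r.
\]
Letting $r\to\infty$ we get $\abs{x}_1\leq C\norm{x}$. Cut the basis into blocks of cardinal $2^j$ and take the difference basis in each of them. By~\eqref{eq:diff} the partial sum projections are uniformly bounded. But alternating signs map a vector of norm $1$ to a vector of norm at least $\varphi(2^j)\geq2^j/C$. This contradicts~\eqref{eq:principle}.

\underline{Second case:} $\theta\deq C\varphi(s)/s<1$ for some $s$, necessarily $s\geq2$. By~\eqref{eq:tensor} the dilation $(Dx)_n\deq x_{\ceil{n/s}}$ satisfies $\norm{Dx}\leq\theta s\norm{x}$. Let $y$ be a conditional expectation of a finitely supported $x$. Since $y$ is a mean of rearrangements of $x$,
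\[
y_n^*\leq\frac1n\sum_{i\leq n}x_i^*=\int_0^1x^*_{\ceil{nt}}\,dt\leq\sum_{r\geq1}s^{1-r}(D^rx^*)_n,
\]
where the integral has been split at the points $s^{-r}$. Hence $\norm{y}^p\leq s^p\sum_{r\geq1}\theta^{rp}\norm{x}^p$. With scales of cardinal $2^j$, the space $X$ is thus a multiscale space with the averaging property, and all its weights are equal to $1$. This contradicts Proposition~\ref{propo:growth}.
\end{proof}

\subsection{Conditional bases in $\Snu$}

\begin{theo}
\label{theo:Snu}
Every space $\Snu$ has a conditional basis.
\end{theo}

\begin{proof}
Multiplying the coefficients of scale $j$ by $2^{\alphamin j}$, we may assume that $\alphamin=0$. We shall use three facts, which are immediate from \S~\ref{sec:Snu}.
\begin{itemize}
\item If $x\in\Snu$ then $\max_k\abs{x_{j,k}}\leq2^{o(j)}$, and $\Snu$ is stable under multiplication of scale $j$ by a factor $2^{o(j)}$.
\item A sequence having at each large scale $2^{\beta j+o(j)}$ non-zero coefficients, all equal to $2^{-\alpha j}$, belongs to $\Snu$ if and only if $\beta\leq\nu(\alpha)$.
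\item Vectors supported on single scales tending to infinity, and dominated in modulus up to rearrangement by the corresponding scales of a fixed $z\in\Snu$, tend to $0$.
\end{itemize}

Suppose that $\Snu$ has $(U)$. We first show that
\begin{equation}
\nu(\alpha+h)\geq1\wedge\bigl(\nu(\alpha)+\nu(h)\bigr)\qquad(\alpha,h\geq0).
\label{eq:super}
\end{equation}
Let $0\leq\beta\leq\nu(\alpha)$ and $0\leq\beta'\leq\nu(h)$, with $\beta+\beta'<1$. At each large scale $j$ choose $\floor{2^{\beta j}}$ disjoint sets of $1+\floor{2^{\beta'j}}$ indices. In each set distinguish one index $n_i$, and let $u_i$ be equal to $2^{-hj}$ on the other indices of the set. By the three facts above, $x_{n_i}u_i\to0$ for every $x\in\Snu$. We apply Lemma~\ref{lemm:shear} to the element $x$ of $\Snu$ equal to $2^{-\alpha j}$ at the distinguished indices and to $0$ elsewhere. The sum $\sum_ix_{n_i}u_i$ belongs to $\Snu$, so $\beta+\beta'\leq\nu(\alpha+h)$, and \eqref{eq:super} follows.

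\underline{First case:} There is $h_0\in(0,1)$ such that $\nu(h)\leq h$ for $0<h\leq h_0$. Then $\nu(0)=0$. Let $N_j\deq\floor{2^{h_0j}}$. We claim that $\sum_{k<N_j}\abs{x_{j,k}}\leq2^{o(j)}$ for every $x\in\Snu$. Fix an integer $L\geq1$, put $\eta\deq h_0/L$, and let $j$ be large. For $0\leq l\leq L$, by~\eqref{eq:Snu} at most $2^{(l+1)\eta j}$ coefficients have modulus in $[2^{-l\eta j},2^{-(l-1)\eta j})$, and they contribute at most $2^{2\eta j}$. No coefficient has modulus $2^{\eta j}$ or more, and those below $2^{-h_0j}$ contribute at most $1$. Since $L$ is arbitrary, the claim is proved.

Take the difference basis on the first $N_j$ indices of each scale. By~\eqref{eq:diff}, a partial sum of the block $x^j$ is a coordinate projection of $x^j$ plus a single coefficient of size at most $2^{o(j)}$, so it tends to $0$. By Lemma~\ref{lemm:block} we obtain an unconditional basic sequence. Alternating signs map $\sum_je^{j,N_j-1}\in\Snu$ to an element of $\Snu$ with $N_j$ coefficients of modulus at least $1$ at scale $j$. Thus $\nu(0)\geq h_0$, a contradiction.

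\underline{Second case:} There are $h_n\to0^+$ with $\nu(h_n)>h_n$. For $\alpha\geq0$ and $h>0$, iteration of~\eqref{eq:super} gives
\[
\nu(\alpha+h)\geq1\wedge\bigl(\nu(\alpha)+\floor{h/h_n}h_n\bigr)\longrightarrow1\wedge(\nu(\alpha)+h).
\]
So the condition~\eqref{eq:AB} of Aubry and Bastin holds, and $\Snu$ is a Fréchet space. By Theorem~\ref{theo:bases} it is nuclear. But the $e^{j,k}$ form a bounded set, while the continuous norm $\norm{x}\deq\sup_{j,k}2^{-j/2}\abs{x_{j,k}}$ satisfies $\sum_{j,k}\norm{e^{j,k}}=\infty$. This contradicts Lemma~\ref{lemm:GP}.
\end{proof}

\paragraph*{Remark.}
We do not know whether every locally $p$-convex F-space with $(U)$ is a nuclear Fréchet space.

\section{Diametral dimension}
\label{sec:diam}

We end with the invariant that was used in~\cite{AB2} to measure the non-nuclearity of $\Snu$. Below $U,V,W$ denote absolutely convex neighbourhoods of $0$ in a Fréchet space $E$. For $B\subset E$, the Kolmogorov diameter $\delta_n(B,U)$ is the infimum of the $\delta>0$ such that $B\subset\delta U+L$ for some subspace $L$ of dimension at most $n$. The two diametral dimensions are
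\begin{align*}
\Delta(E)&\deq\{\xi:\forall U\ \exists V,\ \xi_n\delta_n(V,U)\to0\},\\
\Delta_b(E)&\deq\{\xi:\forall U\ \forall B\text{ bounded},\ \xi_n\delta_n(B,U)\to0\}.
\end{align*}
Their equality was announced in~\cite{Mityagin}, with a reference to joint work of Bessaga, Mityagin, Pe{\l}czy\'nski and Rolewicz. It is trivial for non-Montel spaces and false for Montel spaces that are not Schwartz. The Schwartz case was studied by Bastin and Demeulenaere~\cite{BD}, and by Demeulenaere, Frerick and Wengenroth~\cite{DFW}, who proved it for hilbertizable spaces and left the general case as a conjecture. The missing step is obtained by using the same approximating subspace twice.

\begin{theo}
\label{theo:diam}
For every Fréchet--Schwartz space $E$ we have $\Delta(E)=\Delta_b(E)$.
\end{theo}

\begin{proof}
Clearly $\Delta(E)\subset\Delta_b(E)$. Let $\xi\in\Delta_b(E)$. By \cite[Proposition~1.1]{DFW}, for every $V$ there is $W$ such that $(\xi_n\delta_n(W,V))$ is bounded. Given $U$, choose $V\subset U$ precompact with respect to $U$, and then such a $W$. Shrinking $W$, we may also assume that $\delta_n(W,V)\to0$.

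Let $\eps>0$. There are a finite set $P$ with $V\subset P+\eps U$ and a constant $C$ with $P\subset CW$. If $W\subset\delta V+L$ for a subspace $L$, then
\[
V\subset CW+\eps U\subset(C\delta+\eps)U+L,\qquad\text{hence}\qquad W\subset\delta(C\delta+\eps)U+L.
\]
It follows that $\delta_n(W,U)\leq\delta_n(W,V)\bigl(C\delta_n(W,V)+\eps\bigr)$ for all $n$. Thus
\[
\limsup_n\abs{\xi_n}\delta_n(W,U)\leq\eps\sup_n\abs{\xi_n}\delta_n(W,V),
\]
and since $\eps$ is arbitrary, $\xi\in\Delta(E)$.
\end{proof}

\end{document}
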